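\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The asymptotic size of square-sum-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $SF(n)$ be the largest size of a subset of $\{1,\dots,n\}$ in which no non-empty subset adds up to a square. Erd\H{o}s asked for $SF(n)$ in 1986, and Nguyen and Vu proved that it is $n^{1/3+o(1)}$. We obtain the asymptotic formula $SF(n)=(\gamma n)^{1/3}+O(n^{1/3-\delta})$, where $\gamma$ is a rational number defined in terms of quadratic residues, and we describe the nearly extremal sets. We show that $\gamma\ge 80/21$, so the classical construction, which gives $2$ in place of $\gamma$, is not optimal. For cubes and all higher powers we prove that it is asymptotically optimal, as Alon and Freiman had shown for exponents at least six.
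\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of positive integers, write $S_A$ for the set of sums of its non-empty subsets, and put $\Sigma(A):=S_A\cup\{0\}$. We call $A$ \emph{square-sum-free} if there is no square in $S_A$. The following question is due to Erd\H{o}s \cite{Erdos}.

\begin{question}\label{q:main}
How large can a square-sum-free subset of $[n]:=\{1,\dots,n\}$ be?
\end{question}

Let $SF(n)$ be the answer, and let $SF_k(n)$ be the corresponding quantity for $k$-th powers, so that $SF=SF_2$. The classical lower bound comes from Erd\H{o}s' construction.

\begin{example}\label{ex:1}
Let $q$ be square-free and let $A:=\{q,2q,\dots,jq\}$, where $jq\le n$ and $1+\dots+j<q^{k-1}$. Every element of $S_A$ is divisible by $q$ but not by $q^k$, and so is not a $k$-th power. The best choice of $q$ gives
\begin{equation}\label{eq:classical}
SF_k(n)\ge (1+o(1))\,2^{1/(k+1)}n^{(k-1)/(k+1)}.
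\end{equation}
\end{example}

Alon and Freiman \cite{AF} proved that equality holds in \eqref{eq:classical} for $k\ge6$, leaving the exponents $2,3,4,5$ open. For squares, \eqref{eq:classical} gives about $(2n)^{1/3}$. Upper bounds were found by Alon \cite{Alon}, Lipkin \cite{Lipkin}, Alon and Freiman \cite{AF} and S\'ark\"ozy \cite{Sarkozy}, whose estimates are, in this order,
$$O(n/\log n),\qquad n^{3/4+o(1)},\qquad n^{2/3+o(1)},\qquad O(\sqrt{n\log n}).$$
The correct exponent was established by Nguyen and Vu \cite{NV}, who proved that
\begin{equation}\label{eq:NV}
SF(n)\le n^{1/3}(\log n)^C
\end{equation}
for some constant $C$. This is the best published bound that we know of. Vu \cite{Vu} expected that the logarithm can be removed.

In this paper we find an asymptotic formula for $SF(n)$. It is not the one suggested by \eqref{eq:classical}, because there is a better construction.

\begin{example}\label{ex:2}
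Let $g$ be square-free, and let $A$ consist of the $80g-1$ smallest positive integers congruent to $-g$ modulo $1680g^2$. If a sum of $t$ elements of $A$ is a square, then $g\mid t$ and $-t/g$ is a square modulo $1680$. But none of $-1,\dots,-79$ is a square modulo $1680$ (see Section \ref{sec:characters}). Thus $A$ is square-sum-free. Since $A\subset[134400g^3]$, we get
$$SF(n)\ge(1+o(1))(80n/21)^{1/3}.$$
Here $(80/21)^{1/3}=1.561\dots$, while $2^{1/3}=1.259\dots$
\end{example}

For integers $a$ and $Q\ge1$, let $\kappa(a,Q)$ be the least positive integer $t$ such that $ta$ is a square modulo $Q$ (zero counts as a square). Any set of fewer than $\kappa(a,Q)$ positive integers congruent to $a$ modulo $Q$ is square-sum-free. Define
\begin{equation}\label{eq:gamma}
\gamma:=\sup_{a,Q}\frac{\kappa(a,Q)^2}{Q}.
\end{equation}

\begin{theorem}\label{thm:main}
The supremum in \eqref{eq:gamma} is attained, and $\gamma\ge80/21$. There is a constant $\delta>0$ such that
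$$SF(n)=(\gamma n)^{1/3}+O(n^{1/3-\delta}).$$
\end{theorem}

The proof gives an effective bound for a modulus $Q$ at which the supremum is attained. So $\gamma$ is a rational number that can in principle be found by a finite computation. We have not carried out this computation, and we do not know whether $\gamma=80/21$. Whatever its value, the nearly extremal sets are essentially single residue classes.

\begin{theorem}\label{thm:stability}
Let $A\subset[n]$ be square-sum-free, with $|A|=(1+o(1))SF(n)$. Then there are $a$ and $Q$ with $\kappa(a,Q)^2=\gamma Q$ such that $A$ differs from $\{x\in[n]: x\equiv a \pmod Q\}$ in $o(n^{1/3})$ elements.
\end{theorem}

Both results rest on an inverse theorem that remains valid a power of $n$ below the extremal size. Its two alternatives correspond to the two examples.

\begin{theorem}\label{thm:inverse}
There are positive constants $\ep_0$ and $C$ with the following property. Fix $0<\ep\le\ep_0$, let $n$ be large, and let $A\subset[n]$ be square-sum-free with $|A|\ge n^{1/3-\ep}$. Then we can remove at most $|A|n^{-3\ep}$ elements from $A$ so that one of the following holds.
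\begin{itemize}
\item The remaining elements have a common divisor $q\ge|A|^2/3$.
\item There are a square-free $h\ge n^{1/3-C\ep}$ and an integer $a$ such that every remaining element is congruent modulo $h^2$ to $aht$ for some integer $|t|\le n^{C\ep}$.
\end{itemize}
\end{theorem}

We also settle the other three exponents left open in \cite{AF}. Squares turn out to be the only powers for which Example \ref{ex:1} is not asymptotically optimal.

\begin{theorem}\label{thm:powers}
For every $k\ge3$ there is $\delta_k>0$ such that
$$SF_k(n)=\big(2^{1/(k+1)}+O(n^{-\delta_k})\big)n^{(k-1)/(k+1)}.$$
\end{theorem}

\emph{Notation.} The symbols $O,\Omega,\Theta,o$ refer to the limit in which the main parameter ($n$, $N$, $X$ or $Z$) tends to infinity. Implied constants may depend on quantities that have been declared fixed, except that the constant in an exponent $O(\ep)$ or $O(\delta)$ does not depend on $\ep$ or $\delta$. We write $e(x):=\exp(2\pi ix)$, and $|I|$ is the length of a real interval $I$. We often use the fact that $q$ has $q^{o(1)}$ divisors, and that there are $q^{o(1)}$ real characters modulo $q$.

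\section{The main ideas}\label{sec:ideas}

As in \cite{NV}, we first find a large generalized arithmetic progression (GAP) among the subset sums, and then look for a square in it. For the first step we use a theorem of Conlon, Fox and Pham \cite{CFP}, which refines the work of Szemer\'edi and Vu \cite{SV}. It produces a GAP whose distance from the origin, in each coordinate, is at most a constant times its own size.

\begin{definition}\label{def:regular}
Fix $0<c_0\le1$. Let $y(x)=q_1x_1+\dots+q_dx_d$ be a linear form with integer coefficients, and let $1\le L_1\le\dots\le L_d$. Let $\mathcal B=I_1\times\dots\times I_d\subset\R^d$ be a box with integer vertices such that
$$I_i\subset[-L_i,L_i],\qquad |I_i|\ge c_0L_i .$$
If $y$ is non-negative and injective on $\mathcal B\cap\Z^d$, we call $G:=y(\mathcal B\cap\Z^d)$ a \emph{regular GAP} of rank $d$, with \emph{steps} $q_i$ and \emph{scales} $L_i$.
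\end{definition}

The steps of a regular GAP are non-zero. If $G\subset[0,N]$ and $g$ is the greatest common divisor of the steps, then
\begin{equation}\label{eq:regular}
|q_i|L_i=O(N),\qquad L_1\cdots L_d=O(|G|)=O(N/g).
\end{equation}

Suppose that $A\subset[n]$ has $m\approx n^{1/3}$ elements. Rank one leads to Example \ref{ex:1}. In rank three or more the GAP is so dense that Weyl's inequality finds a square. The difficulty lies in rank two. There the GAP may have only about $m^3$ elements, spread over $[0,Z^2]$ with $Z^2\approx mn$. Finding a square amounts to finding $z\approx Z$ for which some $\alpha z^2$ falls, modulo one, in a given interval of length $m^3/Z^2$. Weyl's method needs this length to exceed $Z^{-1/2}$, which means $m>n^{1/3}$. To obtain the constant we go a little beyond this square root barrier.

\begin{lemma}[Main lemma]\label{lem:main}
Put $\sigma:=10^{-7}$. Let $G$ be a regular GAP of rank two, let $Z^2:=\max(|q_1|L_1,|q_2|L_2)$ be large, and assume that
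$$L_1\ge Z^{1/2-\sigma},\qquad L_1L_2\ge Z^{3/2-\sigma}.$$
If $G$ contains no positive square, then there is a square-free $h$ such that
$$h\mid q_1,\qquad h^2\mid q_2,\qquad L_1=O\big(h\,(|q_2|/h^2)^{2/5}\big).$$
\end{lemma}

The exception is real, as Example \ref{ex:2} shows.

For GAPs symmetric about the origin, a question raised by Croot, Lyall and Rice \cite{CLR}, the barrier has already been passed. Dietmann and Elsholtz \cite{DE} showed that a proper symmetric GAP of rank two in $[-Z^2,Z^2]$ with no non-zero square has at most $Z^{40/27+o(1)}$ elements. They use an idea of Zaharescu \cite{Za}, which is also our starting point. To solve $z^2\equiv bt\pmod q$, choose a small $s$ for which $bs\equiv\lambda^2$, put $t=sr^2$, and solve the linear congruence $z\equiv\lambda r$.

In the symmetric case any short vector of the lattice $\{(r,z):z\equiv\lambda r\}$ will do. Our box need not contain the origin, so we need a lattice point in a prescribed place. This may fail when the lattice has a very short vector. We deal with this in two steps. First, if $q$ has suitable small prime factors, we change the sign of $\lambda$ modulo these primes one at a time. Either some lattice on the way is well balanced, or we get a solution in which $r$ is tiny. Second, we run the argument for $64$ values of $s$ whose square roots are proportional to a basis of a multiquadratic field. A determinant shows that $r$ cannot be tiny for all of them. (Linear independence of square roots over $\Q$ has been used before in the study of modular square roots; see \cite{KSSZ}.)

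Once the main lemma is available, only a congruence obstruction is left. A counting argument shows that the most efficient way to use it is to fill one residue class, and this leads to the constant $\gamma$.

\section{Tools from additive combinatorics}\label{sec:comb}

A GAP $\{\sum q_ix_i: a_i\le x_i\le b_i,\ x_i\in\Z\}$ is \emph{proper} if the sums defining it are distinct. The next lemma is \cite[Theorem 1.5]{CFP}, with the parameters there set to $\beta=4$ and $\eta=1/2$.

\begin{lemma}[Conlon, Fox and Pham]\label{lem:CFP}
There are constants $0<c\le1$ and $d_0$ with the following property. Let $A\subset[n]$ have $m\ge n^{1/4}$ elements, and let $m^{1/2}\le s\le cm/\log m$. Then there are sets $A'\subset\hat A\subset A$ with $|A'|\le s$ and $|A\setminus\hat A|=O(s\log m)$, and a proper GAP
$$P=\Big\{\sum_{i=1}^d q_ix_i: a_i\le x_i\le b_i\Big\}\supset\hat A\cup\{0\},\qquad d\le d_0,$$
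such that the GAP $\{\sum q_ix_i:0\le x_i\le cs(b_i-a_i)\}$ is proper and has a translate inside $\Sigma(A')$.
\end{lemma}

In the applications of Definition \ref{def:regular} we take $c_0:=c/4$.

\begin{corollary}\label{cor:structure}
Fix $0<\ep<1/100$ and let $n$ be large. Let $A\subset[n]$ have $m\ge n^{1/3-\ep}$ elements, and put $s:=mn^{-4\ep}$. There are disjoint sets $A',B\subset A$ with $|A'|\le s$ and $|B|\ge(1-n^{-3\ep})m$, integers $q_1,\dots,q_d$ with $1\le d\le d_0$, and integers $1\le w_1\le\dots\le w_d$ such that
\begin{itemize}
\item every element of $B$ has the form $\sum q_ix_i$ with integers $|x_i|\le w_i$;
\item $\Sigma(A')$ contains a regular GAP $G\subset[0,sn]$ with steps $q_i$ and scales $L_i=2sw_i$;
\item $L_1\cdots L_d=\Omega(s^dm)$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:CFP} and put $B:=\hat A\setminus A'$. Since $0\in P$, we may take $a_i\le0\le b_i$ to be integers. Put $w_i:=b_i-a_i$, discard the coordinates with $w_i=0$, and reorder the rest. Then $2^dw_1\cdots w_d\ge|P|\ge m/2$, which gives the third claim. The translate in Lemma \ref{lem:CFP} starts at an element of $\Sigma(A')$. This element is $\sum q_ix_i^0$ with $|x_i^0|\le sw_i$. The box with sides $I_i:=[x_i^0,x_i^0+\lfloor csw_i\rfloor]$ has the required properties.
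\end{proof}

We need two more simple facts. The first follows by adding the $t_j$ one at a time.

\begin{fact}\label{fact:extend}
Let $I$ be a set of at least $w$ consecutive integers, and let $t_1,\dots,t_r$ be integers with $|t_j|\le w$. Put $N^{\pm}:=\sum_j\max(\pm t_j,0)$. Then every integer in $[\min I-N^-,\max I+N^+]$ is an element of $I$ plus a (possibly empty) subsum of the $t_j$.
\end{fact}

\begin{fact}\label{fact:weights}
Suppose that $m$ positive integers have sum $N$, and that no value occurs among them more than $\mu$ times. Then $m^2/\mu+m\le2N$. In particular, $m^3\le\mu N^2$.
\end{fact}

\begin{proof}
If $j$ occurs $m_j$ times, then
$$m^2=\sum_jm_j\Big(m_j+2\sum_{i<j}m_i\Big)\le\mu\sum_j(2j-1)m_j=\mu(2N-m).$$
The second claim follows from the inequality of arithmetic and geometric means.
\end{proof}

\section{Tools from number theory}\label{sec:nt}

\emph{Three classical estimates.} Burgess' bound \cite{Burgess} states that for every non-principal character $\chi$ modulo $q$ and every interval $I$ of length $H\ge1$,
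\begin{equation}\label{eq:burgess}
\Big|\sum_{t\in I}\chi(t)\Big|\le H^{1/2}q^{3/16+o(1)}.
\end{equation}
The large sieve \cite[Chapter 7]{IK} states that, with $\chi$ running over the primitive characters of conductor at most $F$,
\begin{equation}\label{eq:sieve}
\sum_\chi\Big|\sum_{t\le N}c_t\chi(t)\Big|^2\le(N+F^2)\sum_{t\le N}|c_t|^2.
\end{equation}
We use Weyl's inequality in the following form \cite[Section 4]{GT}. Fix $k$, and let $\|\cdot\|_{\R/\Z}$ be the distance to the nearest integer. If $0<\zeta<1/2$ and $|\sum_{z=1}^Ke(\alpha z^k)|\ge\zeta K$, then
\begin{equation}\label{eq:weyl}
\|r\alpha\|_{\R/\Z}\le\zeta^{-O(1)}K^{-k}\quad\text{for some integer }1\le r\le\zeta^{-O(1)}.
\end{equation}

\emph{Quadratic residues.} The next two lemmas are standard consequences of \eqref{eq:burgess} and \eqref{eq:sieve}. The idea of the second goes back to Linnik.

\begin{lemma}\label{lem:interval}
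There is an effective constant $C$ such that, if $(b,q)=1$, every interval of length $Cq^{2/5}$ contains an integer $t$ coprime to $q$ for which $bt$ is a square modulo $q$.
\end{lemma}

\begin{lemma}\label{lem:most}
Fix $0<\sigma<1$ and let $X$ be large. There is a set $\mathcal F$ of at most $X^{\sigma/4}$ integers, all greater than $X^{\sigma/2}$, with the following property. If $q\le X^2$ has no divisor in $\mathcal F$ and $(b,q)=1$, then $bt$ is a square modulo $q$ for some positive integer $t\le X^\sigma$ coprime to $q$.
\end{lemma}

\emph{Powers in dense progressions.} The next lemma disposes of the ranks above two for squares, and of the ranks above one for higher powers.

\begin{lemma}\label{lem:dense}
Fix $k\ge2$ and $d\ge1$. There is $\delta>0$ such that, for large $N$, every regular GAP $G\subset[0,N]$ of rank $d$ with $L_1\ge N^{1/5}$ and $L_1\cdots L_d\ge N^{1-\delta}$ contains a positive $k$-th power.
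\end{lemma}

\emph{A quadratic congruence in a thin region.} The last lemma is the heart of the paper. From now on $\eta:=10^{-5}$.

\begin{lemma}\label{lem:core}
Let $X$ be large and let $1\le q\le X^2$ be an integer. Let $b$ and $s_0\ge1$ be integers coprime to $q$ such that $bs_0$ is a square modulo $q$. Let $\tau_0,\beta,U,W$ be positive reals with $8\le W+\beta U\le X^2$, and put $R:=U/\sqrt{s_0}$. Suppose that $q=q_0f$, where $f$ is a (possibly empty) product of distinct odd primes that are at most $X^{\eta/10}$ and do not divide $q_0$. Suppose also that
\begin{equation}\label{eq:corehyp}
R\ge X^{1/25},\qquad q_0\le X^{10\eta}W,\qquad q\le X^{-\eta/4}RW.
\end{equation}
Then there are integers $t>0$ and $z$ such that
\begin{equation}\label{eq:target}
z^2\equiv bt\pmod q,\qquad \tau_0\le\sqrt t\le\tau_0+U,\qquad 0\le z-\beta\sqrt t\le W.
\end{equation}
\end{lemma}

Section \ref{sec:characters} contains the proofs of Lemmas \ref{lem:interval} and \ref{lem:most}, the basic properties of $\gamma$, and the lower bounds. Lemmas \ref{lem:dense}, \ref{lem:core} and \ref{lem:main} are proved in Sections \ref{sec:dense}, \ref{sec:core} and \ref{sec:mainlemma}. We deduce the theorems in Sections \ref{sec:rankone} and \ref{sec:ranktwo}.

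\section{Proof of Lemmas \ref{lem:interval} and \ref{lem:most}, and the lower bounds}\label{sec:characters}

Let $\mathcal X$ be the group of real characters modulo $q$. A unit is a square exactly when every $\chi\in\mathcal X$ takes the value $1$ on it. So the number of $t$ in an interval $I$, coprime to $q$, for which $bt$ is a square modulo $q$ is
\begin{equation}\label{eq:count}
\frac1{|\mathcal X|}\sum_{\chi\in\mathcal X}\chi(b)\sum_{t\in I}\chi(t).
\end{equation}
For the principal character, the inner sum is $|I|\varphi(q)/q+O(q^{o(1)})$.

\begin{proof}[Proof of Lemma \ref{lem:interval}]
Take $|I|=Cq^{2/5}$. By \eqref{eq:burgess}, the other characters contribute at most $C^{1/2}q^{1/5+3/16+o(1)}$ to the double sum. As $1/5+3/16<2/5$, the count \eqref{eq:count} is positive for every $q$ once $C$ is large. All the estimates used are effective.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:most}]
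Put $S:=X^\sigma$, $l:=\lceil4/\sigma\rceil$ and $\nu:=\sigma/(8l+8)$. Call a primitive real character $\chi$, with conductor in $(1,X^2]$, \emph{bad} if
$$\Big|\sum_{t\le S/j}\chi(t)\Big|>SX^{-\nu}$$
for some positive integer $j$. In that case $j<X^\nu$, and the conductor exceeds $SX^{-\nu}>X^{\sigma/2}$. For fixed $j$, the $l$-th power of the sum has length at most $S^l$ and coefficients at most $X^{o(1)}$. Since $S^l\ge X^4$, \eqref{eq:sieve} gives
$$\sum_\chi\Big|\sum_{t\le S/j}\chi(t)\Big|^{2l}\le S^{2l}X^{o(1)}.$$
Hence there are at most $X^{(2l+1)\nu+o(1)}\le X^{\sigma/4}$ bad characters. Let $\mathcal F$ be the set of their conductors.

If $q$ has no divisor in $\mathcal F$, each non-principal $\chi\in\mathcal X$ is induced by a primitive $\chi^*$ that is not bad. Thus
$$\Big|\sum_{t\le S}\chi(t)\Big|\le\sum_{j\mid q}\Big|\sum_{t\le S/j}\chi^*(t)\Big|\le SX^{-\nu+o(1)},$$
and \eqref{eq:count} is positive for $I=[1,S]$.
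\end{proof}

\subsection{The constant $\gamma$}

\begin{proposition}\label{prop:gamma}
The ratio $\kappa(a,Q)^2/Q$ takes only finitely many values greater than $1$. Its maximum $\gamma$ is attained with $(a,Q)=1$ and $Q$ effectively bounded, and $\gamma\ge80/21$.
\end{proposition}

\begin{proof}
Let $p$ be a prime dividing both $a$ and $Q$. Directly from the definition,
\begin{equation}\label{eq:reduce}
\kappa(a,Q)=\begin{cases}
\kappa(a,Q/p)&\text{if }p^2\nmid Q,\\
\kappa(a/p^2,Q/p^2)&\text{if }p^2\mid Q\text{ and }p^2\mid a,\\
p\,\kappa(a/p,Q/p^2)&\text{if }p^2\mid Q\text{ and }p^2\nmid a.
\end{cases}
\end{equation}
(In the last case, $ta\equiv z^2\pmod Q$ forces $p\mid z$ and then $p\mid t$.) By iteration, the ratio of any pair is the ratio of a coprime pair divided by a positive integer. For coprime pairs, Lemma \ref{lem:interval} shows that the ratio is $O(Q^{-1/5})$. It remains to check that $\kappa(-1,1680)=80$.

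The $t\in[80]$ for which $-t$ is a square modulo $16$ and modulo $3$ are
$$12,\ 15,\ 23,\ 32,\ 39,\ 44,\ 47,\ 48,\ 60,\ 63,\ 71,\ 80.$$
The condition modulo $5$ leaves $15,39,44,60,71,80$. These are congruent to $1,4,2,4,1,3$ modulo $7$, so the condition modulo $7$ leaves only $80$.
\end{proof}

\subsection{The lower bounds}\label{sec:lower}
Choose $Q_0$ and $1\le a_0\le Q_0$ so that $\kappa_0:=\kappa(a_0,Q_0)$ satisfies $\kappa_0^2=\gamma Q_0$. The square-free numbers coprime to $a_0$ have counting function $c'x+O(\sqrt x)$ for some $c'>0$. So one of them, $g$, equals $(n/(\kappa_0Q_0))^{1/3}+O(n^{1/6})$. By \eqref{eq:reduce} we have $\kappa(ga_0,g^2Q_0)=g\kappa_0$. Taking elements of the class $ga_0$ modulo $g^2Q_0$, we obtain
$$SF(n)\ge\min\Big(g\kappa_0,\frac n{g^2Q_0}\Big)-1=(\gamma n)^{1/3}-O(n^{1/6}).$$

For Theorem \ref{thm:powers}, let $C$ be a large constant, and use Example \ref{ex:1} with $j=\lfloor n/q\rfloor$ and a square-free
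$$q=(1+\theta n^{-1/(k+1)})(n^2/2)^{1/(k+1)},\qquad C\le\theta\le2C.$$
Then $j(j+1)/2<q^{k-1}$, and $j$ has the required size.

\begin{remark}
The error term in Theorem \ref{thm:main} is unbounded. Let $g$ be a large prime, let $r$ be its least quadratic non-residue, and put $n=\kappa_0Q_0g^3$. To the $g\kappa_0-1$ multiples of $g$ used above we can add any $r-1$ numbers congruent to $r$ modulo $g$, because a sum involving one of them is a non-residue. Thus $SF(n)\ge(\gamma n)^{1/3}+r-2$.
\end{remark}

\section{Proof of Lemma \ref{lem:dense}}\label{sec:dense}

Let $g$ be the greatest common divisor of the steps, and put $q_i':=q_i/g$. By \eqref{eq:regular}, $g=O(N^\delta)$. Let $\nu_0$ be the uniform probability measure on the proper GAP $\{\sum q_i'x_i:0\le x_i\le|I_i|/3\}$. Some translate $\nu$ of $\nu_0*\nu_0*\nu_0$ is supported on $G/g$, and $\nu(0)\le1/2$. Write $\widehat\nu_0(\theta):=\sum_x\nu_0(x)e(-\theta x)$. Parseval's identity and the sum of a geometric series give
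\begin{equation}\label{eq:nu}
\int_0^1|\widehat\nu_0|^2=O(N^{\delta-1}),\qquad |\widehat\nu_0(\theta)|=O\Big(\frac1{L_i\|q_i'\theta\|_{\R/\Z}}\Big)\quad(1\le i\le d).
\end{equation}

Put $p(z):=g^{k-1}z^k$, $K:=\lceil N^{1/k}/g\rceil$ and $T:=p(K)-p(K-1)$. Then $T=O(N^{1-1/k})$ and $KT=O(N)$. It suffices to show that $M:=\sum_{z=1}^K\nu(p(z))$ is positive. Every positive element of $G/g$ has the form $p(z)-j$ with $1\le z\le K$ and $0\le j<T$. Therefore
$$M':=\frac1T\sum_{z=1}^K\sum_{j=0}^{T-1}\nu(p(z)-j)\ge\frac1{2T}=\Omega(K/N).$$
By Fourier inversion, $M-M'=O\big(K\int_0^1|\widehat\nu_0|^2\Phi\big)$, where
$$\Phi(\theta):=|\widehat\nu_0(\theta)|\cdot\Big|\frac1K\sum_{z=1}^Ke(\theta p(z))\Big|\cdot\min(1,T\|\theta\|_{\R/\Z}).$$
In view of \eqref{eq:nu}, we are done if $\Phi\le N^{-2\delta}$ everywhere.

Suppose that $\Phi(\theta)>N^{-2\delta}$, so that each of the three factors exceeds $N^{-2\delta}$. By \eqref{eq:weyl} applied to $\alpha=g^{k-1}\theta$, we can write $\theta=b/r+\theta'$ with integers $b$ and $1\le r\le N^{O(\delta)}$, and with $|\theta'|\le N^{-1+O(\delta)}$. By \eqref{eq:nu} and \eqref{eq:regular}, both $\|q_i'\theta\|_{\R/\Z}$ and $|q_i'\theta'|$ are at most $N^{O(\delta)}/L_i$. For small $\delta$ it follows that
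$$\|q_i'b/r\|_{\R/\Z}\le N^{-1/5+O(\delta)}<1/r .$$
So $r\mid q_i'b$ for every $i$, and hence $r\mid b$. Now the third factor of $\Phi(\theta)$ is at most $T|\theta'|\le N^{-1/k+O(\delta)}$. For small $\delta$ this is a contradiction. \qed

\section{Proof of Lemma \ref{lem:core}}\label{sec:core}

We start with a fact about plane lattices. A non-zero vector of a lattice is \emph{primitive} if it is not a proper multiple of another vector of that lattice.

\begin{fact}\label{fact:lattice}
Suppose that a lattice in $\R^2$ of covolume $\Delta$ has a primitive vector whose supremum norm lies in $[4\Delta,1/2]$. Then the lattice meets every translate of $[0,1]^2$.
\end{fact}

\begin{proof}
Let $u$ be this vector, and say $\ell:=|u_1|\ge|u_2|$. Complete $u$ to a basis $u,u'$ with $|u_1'|\le\ell/2$. Since $|u_1u_2'-u_2u_1'|=\Delta$, we have $|u_2'|\le\Delta/\ell+\ell/2\le1/2$. Write the centre of the square in this basis and round both coefficients. This moves the point by at most $1/2$ in the supremum norm.
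\end{proof}

Assume for a contradiction that \eqref{eq:target} has no solution.

\subsection{Many square roots}
The units modulo $q$ fall into $X^{o(1)}$ classes modulo squares. So we can find twelve primes, at most $X^{\eta/120}$ and not dividing $q$, that lie in the same class. Multiplying them in pairs gives pairwise coprime square-free integers $b_1,\dots,b_6>1$, and units $\rho_j$ with $\rho_j^2\equiv b_j\pmod q$. Fix also $\lambda_0$ with $\lambda_0^2\equiv bs_0\pmod q$. For $J\subset[6]$ put
$$b_J:=\prod_{j\in J}b_j,\qquad \rho_J:=\prod_{j\in J}\rho_j,\qquad S:=b_1\cdots b_6\le X^{\eta/10}.$$

\subsection{Changing signs}
We claim that for every $J$ there are integers $r_J,z_J$ such that
\begin{equation}\label{eq:short}
\begin{gathered}
z_J\equiv\lambda_0\rho_Jr_J\pmod{q_0},\qquad 0<r_J<4q_0/W,\\
\big|z_J-\beta r_J\sqrt{s_0b_J}\big|<4q_0\sqrt{b_J}/R.
\end{gathered}
\end{equation}

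Fix $J$, and write $s:=s_0b_J$ and $\lambda:=\lambda_0\rho_J$. Then $\lambda$ is a unit and $\lambda^2\equiv bs\pmod q$. Let
$$\Lambda_0:=\{(r,z)\in\Z^2:z\equiv\lambda r\pmod{q_0}\}.$$
For each choice of signs $\omega=(\omega_p)_{p\mid f}$, let $\Lambda_\omega$ consist of the points of $\Lambda_0$ with $z\equiv\omega_p\lambda r\pmod p$ for all primes $p\mid f$. This lattice has index $q$ in $\Z^2$, and its points satisfy $z^2\equiv bsr^2\pmod q$.

We measure vectors by the supremum norm $|\cdot|$ in the coordinates
$$\Big(\frac{r\sqrt s}U,\ \frac{z-\beta r\sqrt s}W\Big).$$
In these coordinates each $\Lambda_\omega$ has covolume
$$\Delta:=\frac{q\sqrt s}{UW}=\frac{q\sqrt{b_J}}{RW}\le X^{-\eta/5},$$
by \eqref{eq:corehyp}. A point of $\Lambda_\omega$ in the square $[\tau_0/U,\tau_0/U+1]\times[0,1]$ would solve \eqref{eq:target} with $t=sr^2$. By Fact \ref{fact:lattice}, therefore,
\begin{equation}\label{eq:gap}
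\text{no }\Lambda_\omega\text{ has a primitive vector with norm in }[4\Delta,1/2].
\end{equation}

Start with any $\omega$. By Minkowski's theorem, $\Lambda_\omega$ has a primitive vector of norm at most $\sqrt\Delta\le1/2$. By \eqref{eq:gap} its norm is less than $4\Delta$. Let $u=(r,z)$ be the primitive vector of $\Lambda_0$ on the same ray. For any choice of signs $\omega'$, the primitive vector of $\Lambda_{\omega'}$ on this ray is $d_{\omega'}u$, where $d_{\omega'}$ is the product of the primes $p\mid f$ with $z\not\equiv\omega'_p\lambda r\pmod p$.

If $u$ satisfied the congruence modulo $p$ with both signs, then $p$ would divide $r$ and $z$. As $p\nmid q_0$, this would give $u/p\in\Lambda_0$, which is impossible. Hence $d_{\omega^*}=f$ for some $\omega^*$. Pass from $\omega$ to $\omega^*$ by changing one sign at a time. Each step multiplies the norm of the primitive vector by at most $X^{\eta/10}$, and $4\Delta X^{\eta/10}\le1/2$. So by \eqref{eq:gap} the norm stays below $4\Delta$ throughout. We conclude that $|u|<4\Delta/f$, that is,
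$$|r|<4q_0/W,\qquad |z-\beta r\sqrt s|<4q_0\sqrt{b_J}/R.$$
If $r=0$, then $q_0\mid z$ and $|z|<q_0$, so $u=0$. Thus $r\ne0$, and one of $\pm u$ satisfies \eqref{eq:short}.

We also note that $z_\emptyset\ne0$. Otherwise $q_0\mid r_\emptyset$, and the inequalities in \eqref{eq:short} give $W<4$ and $\beta U<4$, contrary to hypothesis.

\subsection{A determinant}
Put $r:=\prod_Jr_J$ and $n_J:=z_Jr/r_J$. By \eqref{eq:corehyp} and \eqref{eq:short}, $r=O(X^{640\eta})$. Consider the $64\times64$ integer matrix $M$, indexed by the subsets of $[6]$, with entries
$$M_{I,J}:=b_{I\cap J}\,n_{I\triangle J}.$$

The numbers $\sqrt{b_J}$ form a basis of the field $K=\Q(\sqrt{b_1},\dots,\sqrt{b_6})$. Let $\psi:K\to\Q$ be the linear map with $\psi(\sqrt{b_J})=n_J$. It is non-zero, as $n_\emptyset\neq0$. Since $\sqrt{b_I}\sqrt{b_J}=b_{I\cap J}\sqrt{b_{I\triangle J}}$, the matrix $M$ represents the bilinear form $(x,x')\mapsto\psi(xx')$. This form is non-degenerate because $K$ is a field. Hence $\det M\ne0$.

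On the other hand, \eqref{eq:short} shows that $M$ is close to a matrix of rank at most one in two senses:
$$M_{I,J}\equiv r\lambda_0\rho_I\rho_J\pmod{q_0},\qquad \big|M_{I,J}-r\beta\sqrt{s_0}\sqrt{b_I}\sqrt{b_J}\big|\le\frac{4rSq_0}R .$$
Expand the determinant by multilinearity in the columns. The congruence shows that $q_0^{63}$ divides $\det M$. The inequality shows that
$$|\det M|=O\Big((rS)^{64}\Big(\beta\sqrt{s_0}+\frac{q_0}R\Big)\Big(\frac{q_0}R\Big)^{63}\Big).$$
Both $\beta\sqrt{s_0}=\beta U/R$ and $q_0/R$ are at most $X^2$. As $|\det M|\ge q_0^{63}$, we obtain
$$R^{63}=O\big((rS)^{64}X^2\big)=O(X^{2.41}).$$
But $R^{63}\ge X^{63/25}=X^{2.52}$. This contradiction proves the lemma. \qed

\section{Proof of Lemma \ref{lem:main}}\label{sec:mainlemma}

Recall that $\sigma=\eta/100$. Let $g:=(q_1,q_2)$. We may assume that $g$ is square-free. Indeed, dividing both steps by a common square factor preserves the hypotheses, and the conclusion for the new GAP implies the conclusion for the old one. (The new value of $Z$ is still large, since its square is at least $L_2$.) As $G\subset[0,2Z^2]$, \eqref{eq:regular} gives $g=O(Z^{1/2+\sigma})$.

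For $x\in\R^2$ put $\|x\|:=\max(|x_1|/L_1,|x_2|/L_2)$, so that $|y(x)|\le2\|x\|Z^2$. Let $\xi_2$ be the midpoint of $I_2$. Of the two points that trisect $I_1$, let $\xi_1$ be one with the larger absolute value. With $c_1:=c_0/6$, the ball of radius $c_1$ about $\xi=(\xi_1,\xi_2)$ lies in $\mathcal B$, and $|\xi_1|\ge c_1L_1$. Since $y\ge0$ on this ball, we also have $y(\xi)\ge c_1Z^2$.

\subsection{Reduction to a congruence}\label{sec:reduction}
Let $v\in\Z^2$ be any primitive vector with $\|v\|\le1/2$, $y(v)>0$ and $\det(v,\xi)\ne0$. Complete it to a basis $v,v'$ of $\Z^2$ in which the $v'$-coordinate of $\xi$ is positive. This coordinate is then $|\det(v,\xi)|$. Put
$$h:=(g,y(v)/g),\qquad q:=\frac{y(v)}{gh}\le Z^2.$$
Both $y(v')/g$ and $g/h$ are coprime to $q$, the latter because $g$ is square-free. Define a unit $b$ modulo $q$ by $(g/h)b\equiv y(v')/g$.

For real $\tau>0$ and $z$, let $x(\tau,z)$ be the point with $v'$-coordinate $h\tau^2$ at which $y$ takes the value $(gz)^2$. Its $v$-coordinate is
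$$\frac{(g/h)z^2-\tau^2y(v')/g}q.$$
So $x(\sqrt t,z)\in\Z^2$ whenever $t>0$ and $z$ are integers with $z^2\equiv bt\pmod q$.

For a small constant $c_2>0$, put
$$\tau_0:=\sqrt{\frac{|\det(v,\xi)|}h},\qquad \beta:=\frac{\sqrt{y(\xi)}}{g\tau_0},\qquad U:=c_2\tau_0,\qquad W:=\frac{c_2\,y(v)}{gZ\|v\|}.$$
Suppose that $\tau_0\le\tau\le\tau_0+U$ and $0\le z-\beta\tau\le W$. The point $x(\tau,\beta\tau)=(\tau/\tau_0)^2\xi$ is within $3c_2$ of $\xi$. Since $\beta\tau$ and $W$ are $O(Z/g)$, we also have
$$\|x(\tau,z)-x(\tau,\beta\tau)\|=\frac{g^2(z^2-\beta^2\tau^2)\|v\|}{y(v)}\le\frac{c_2\,g(2\beta\tau+W)}Z=O(c_2).$$
Thus $x(\tau,z)\in\mathcal B$ if $c_2$ is small enough in terms of $c_0$. We have shown that \emph{any solution of \eqref{eq:target} gives a positive square $(gz)^2$ in $G$}.

The parameters satisfy
\begin{equation}\label{eq:param}
U^2=\Theta\Big(\frac{|\det(v,\xi)|}h\Big),\qquad \frac qW=\Theta\Big(\frac{Z\|v\|}h\Big).
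\end{equation}
Moreover $W+\beta U=\Theta(Z/g)$ lies between $8$ and $Z^2$. We shall apply Lemma \ref{lem:core} with $X=Z$, and it remains to choose $v$.

\subsection{One side is long}
Suppose that $L_2\ge Z^{1-4\eta}$. Take $v=(0,\pm1)$, so that $y(v)=|q_2|$. Then $h$ is square-free, $h\mid q_1$ and $h^2\mid q_2$. We have $q\le|q_2|/h^2\le Z^{1+4\eta}$, and \eqref{eq:param} gives
$$U^2=\Theta(L_1/h),\qquad q/W=O(Z^{4\eta}/h).$$

\emph{Case 1: $h<Z^{5\eta}$.} Lemma \ref{lem:interval} provides an admissible $s_0=O(Z^{2/5+2\eta})$. Then $R^2=U^2/s_0=\Omega(Z^{1/10-8\eta})$. So \eqref{eq:corehyp} holds with $f=1$ and $q_0=q$, and $G$ contains a positive square.

\emph{Case 2: $h\ge Z^{5\eta}$.} Now $W\ge q$. Hence \eqref{eq:target} has a solution as soon as $bt$ is a square modulo $q$ for some integer $t\in[\tau_0^2,(\tau_0+U)^2]$. This interval has length $\Omega(L_1/h)$. If $G$ contains no positive square, Lemma \ref{lem:interval} gives $L_1/h=O(q^{2/5})$, which is the conclusion of the main lemma.

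\subsection{Neither side is long}
Suppose that $L_2<Z^{1-4\eta}$, so that $L_1\ge Z^{1/2+4\eta-\sigma}$. We show that $G$ contains a positive square. Put
$$\rho:=Z^{-1/2-\eta},\qquad M_i:=\rho L_i\ge Z^{2\eta},\qquad V:=M_1M_2\ge Z^{1/2-2\eta-\sigma}.$$
Let $\mathcal V$ be the set of non-zero $v\in\Z^2$ with $\|v\|\le\rho$, and write
$$y'(v):=y(v)/g=q_1'v_1+q_2'v_2.$$
As $y$ is injective on $\mathcal B\cap\Z^2$, we have $0<|y'(v)|\le Z^2$ on $\mathcal V$.

For every positive integer $j$,
\begin{equation}\label{eq:divisible}
|\{v\in\mathcal V:j\mid y'(v)\}|=O(V/j+V/M_1).
\end{equation}
To see this, let $j_1:=(j,q_2')$. If $j\mid y'(v)$, then $j_1\mid v_1$, and $v_1$ determines $v_2$ modulo $j/j_1$. So the count is at most $(2M_1/j_1+1)(2M_2j_1/j+1)$, which gives \eqref{eq:divisible}.

Put $l:=5/\eta$ and $P:=Z^{(1/2-3\eta)/l}$, so that $Z^{\eta/11}\le P\le Z^{\eta/10}$. Let $\mathcal F$ be the set from Lemma \ref{lem:most}, with $X=Z$. Call $v\in\mathcal V$ \emph{bad} if one of the following holds:
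\begin{enumerate}
\item $(v_1,v_2)>Z^\sigma$, where $(v_1,v_2)$ is the greatest common divisor;
\item $|\det(v,\xi)|<Z^{-\sigma}\rho L_1L_2$;
\item $(g,y'(v))>Z^\sigma$;
\item $p^2\mid y'(v)$ for some prime $p\in(P/2,P]$;
\item $y'(v)$ has a divisor in $\mathcal F$.
\end{enumerate}
The first condition holds for $O(M_2+\sum_{j>Z^\sigma}V/j^2)=O(VZ^{-\sigma})$ vectors. The second confines $v_2$, for each $v_1$, to an interval of length $O(Z^{-\sigma}M_2)$, because $|\xi_1|\ge c_1L_1$. So it also holds for $O(VZ^{-\sigma})$ vectors. By \eqref{eq:divisible}, the last three conditions hold for
$$O(VZ^{-\sigma+o(1)}),\qquad O(V/P+VP/M_1),\qquad O(VZ^{-\sigma/4})$$
vectors respectively. In all, $O(VZ^{-\sigma/4})$ vectors are bad.

Let $\mathcal E$ be the set of products of $l$ distinct primes from $(P/2,P]$. It has $P^lZ^{-o(1)}$ elements, each of size $\Theta(P^l)$, and $P^l=Z^{1/2-3\eta}=o(V)$. Fix $f\in\mathcal E$. At least $V/f$ integer points of $[0,M_1]\times[0,M_2]$ give the same value of $y'$ modulo $f$. Subtracting one of them from the others, we find $\Omega(V/P^l)$ vectors $v\in\mathcal V$ with $f\mid y'(v)$. Each $y'(v)$ has $Z^{o(1)}$ divisors. So there are at least $VZ^{-o(1)}$ vectors $v\in\mathcal V$ for which $y'(v)$ has a divisor $f\in\mathcal E$, and one of these is not bad.

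Divide this vector by the greatest common divisor of its coordinates, and change its sign if necessary so that $y(v)>0$. We obtain a primitive vector $v$ with
$$\|v\|\le\rho,\qquad |\det(v,\xi)|\ge Z^{-2\sigma}\rho L_1L_2,\qquad h\le Z^\sigma,$$
in the notation of Section \ref{sec:reduction}. Since $Z^\sigma<P/2$, every prime factor of $f$ divides $q$ exactly once. Also $q$ has no divisor in $\mathcal F$, so Lemma \ref{lem:most} provides an admissible $s_0\le Z^\sigma$. By \eqref{eq:param},
$$R^2=\Omega(Z^{-4\sigma}\rho L_1L_2)=\Omega(Z^{1-\eta-5\sigma}),\qquad q/W=O(Z^{1/2-\eta}).$$
With $q_0:=q/f$ we get $q_0/W=O(Z^{2\eta})$ and $q/(RW)=O(Z^{-\eta/2+3\sigma})$. Thus \eqref{eq:corehyp} holds, and Lemma \ref{lem:core} gives a positive square in $G$. \qed

\section{Proof of the theorems: the rank one case}\label{sec:rankone}

Fix $k\ge2$ and a sufficiently small $\ep>0$. Let $A\subset[n]$ have $m$ elements and no $k$-th power in $S_A$. We assume that
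$$m\ge n^{1/3-\ep}\quad\text{if }k=2,\qquad m\ge n^{(k-1)/(k+1)}\quad\text{if }k\ge3.$$
Apply Corollary \ref{cor:structure} and keep its notation. In particular $s=mn^{-4\ep}$.

We first bound the rank. Put $N:=sn$, and note that $L_1\ge s\ge N^{1/5}$. If $k=2$ and $d\ge3$, then $L_1\cdots L_d=\Omega(s^3m)=\Omega(Nn^{-11\ep})$. If $k\ge3$ and $d\ge2$, then $m^2\ge n$ and $L_1\cdots L_d=\Omega(s^2m)=\Omega(Nn^{-4\ep})$. In both cases Lemma \ref{lem:dense} puts a $k$-th power in $S_A$. Hence $d\le2$ when $k=2$, and $d=1$ when $k\ge3$.

Suppose now that $d=1$, and put $q:=|q_1|$. The set $G/q$ consists of at least $w_1$ consecutive integers, starting at some $x_0\in[0,sn/q]$. The set $B/q$ is contained in $[w_1]$, and its sum is at least $|B|^2/2$. By Fact \ref{fact:extend}, $\Sigma(A)$ contains $qx$ for every integer $x\in[x_0,x_0+|B|^2/2]$.

Let $z\ge0$ be the largest integer with $q^{k-1}z^k\le x_0$. Then $qz\le(sn)^{1/k}$. Since $(q(z+1))^k\notin S_A$,
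$$|B|^2/2\le q^{k-1}\big((z+1)^k-z^k\big)\le q^{k-1}+O\big((sn)^{1-1/k}\big).$$
By the assumption on $m$, the last term is $O(m^2n^{-\ep/2})$. As $q\le n/|B|$, we conclude that
\begin{equation}\label{eq:rankone}
q^{k-1}\ge\big(\tfrac12-O(n^{-\ep/2})\big)m^2,\qquad m^{k+1}\le\big(2+O(n^{-\ep/2})\big)n^{k-1}.
\end{equation}
Together with Section \ref{sec:lower}, this proves Theorem \ref{thm:powers}. For $k=2$ it gives the first alternative of Theorem \ref{thm:inverse}.

\section{Proof of the theorems: the rank two case}\label{sec:ranktwo}

We continue with $k=2$ and $d=2$.

\subsection{The inverse theorem}
We have $Z^2=O(sn)$ by \eqref{eq:regular}, and $s^3\ge n^{1-15\ep}$. Hence $Z\le s^{2+O(\ep)}$. Since $L_1\ge s$ and $L_1L_2\ge s^3$, the main lemma applies when $\ep$ is small. It gives a square-free $h\mid q_1$ and an integer $D\ge1$ such that
\begin{equation}\label{eq:hD}
Q:=|q_2|=h^2D,\qquad L_1=O(hD^{2/5})=O(Q^{1/2}D^{-1/10}).
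\end{equation}
From $QL_2=O(sn)$ and $L_1L_2=\Omega(s^2m)$ we get $Q=O(nL_1/(sm))$. Combining this with \eqref{eq:hD} and $L_1=2sw_1$ yields
$$w_1D^{1/5}=O\Big(\frac n{s^2m}\Big)=O\Big(\frac{n^{1+8\ep}}{m^3}\Big).$$
It follows in turn that
\begin{equation}\label{eq:sizes}
\begin{gathered}
m\le n^{1/3+O(\ep)},\qquad w_1,D\le n^{O(\ep)},\qquad h\ge n^{1/3-O(\ep)},\\
L_2\ge n^{2/3-O(\ep)},\qquad Q\le n^{2/3+O(\ep)}.
\end{gathered}
\end{equation}
For each $x\in B$ fix a representation $x=q_1x_1+q_2x_2$ with $|x_i|\le w_i$, and put $t(x):=x_1$. Then $x\equiv q_1t(x)\pmod Q$. This gives the second alternative of Theorem \ref{thm:inverse}, whose proof is now complete.

\subsection{The congruence obstruction}
Let $m^+,m^0,m^-$ be the numbers of $x\in B$ for which $t(x)$ is positive, zero and negative. Put $N^\pm:=\sum_{x\in B}\max(\pm t(x),0)$.

\begin{proposition}\label{prop:local}
We have $m^0\le n^{1/8}$. After possibly replacing $q_1$, $t$ and $I_1$ by their negatives, we also have
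$$N^-\le L_1,\qquad N^+\le\max\big(\kappa(q_1,Q),4L_1\big).$$
\end{proposition}

\begin{proof}
The elements with $t(x)=0$ are multiples of $h^2$. Dividing them by $h^2$ gives a square-sum-free set of integers at most $n^{1/3+O(\ep)}$. So the first claim follows from \eqref{eq:NV}.

Let $t$ be an integer in $\mathcal T:=[\min I_1-N^-,\max I_1+N^+]$. By Fact \ref{fact:extend}, $t=t'+\sum_{x\in B'}t(x)$ for some integer $t'\in I_1$ and some $B'\subset B$. Add the sum of $B'$ to the elements $y(t',x_2)$ of $G$. This shows that $\Sigma(A)$ contains all integers congruent to $q_1t$ modulo $Q$ in some interval of length $Q|I_2|$ inside $[0,mn]$. The reals $z\ge0$ whose squares lie there form an interval of length
$$\Omega\big(QL_2/\sqrt{mn}\big)\ge n^{1/3-O(\ep)}\,Q/h,$$
by \eqref{eq:sizes}.

Suppose that $q_1t\equiv z_0^2\pmod Q$. Then $h\mid z_0$, because $h$ is square-free and divides $q_1$ and $Q$. As $h^2\mid Q$, every $z\equiv z_0\pmod{Q/h}$ satisfies $z^2\equiv q_1t\pmod Q$. The interval above contains a positive such $z$, and then $z^2\in S_A$. This is impossible. So $q_1t$ is a non-square modulo $Q$ for every integer $t\in\mathcal T$.

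In particular $0\notin\mathcal T$, and after a change of sign we may assume that $\mathcal T\subset(0,\infty)$. Then $N^-<\min I_1\le L_1$, and $\mathcal T$ contains every number between $L_1$ and $N^+$ if $N^+\ge L_1$. Write $\kappa:=\kappa(q_1,Q)$. None of the numbers $\kappa j^2$ with $j\ge1$ lies in $\mathcal T$. If $\kappa\ge L_1$, this gives $N^+<\kappa$. Otherwise some $\kappa j^2$ lies in $[L_1,4L_1]$, and so $N^+<4L_1$.
\end{proof}

The elements with a given value of $t(x)$ lie in one residue class modulo $Q$. So there are at most
$$\mu:=n/Q+1$$
of them. By \eqref{eq:sizes}, $\mu\le2n/Q$.

Now assume that $m^3\ge5n/2$. By \eqref{eq:rankone}, this already forces $d=2$. We claim that
\begin{equation}\label{eq:orders}
m=\Theta(n^{1/3}),\qquad Q=\Theta(m^2),\qquad N^\pm=O(m),\qquad L_2=\Omega(sm).
\end{equation}
Indeed, Propositions \ref{prop:gamma} and \ref{prop:local} and \eqref{eq:hD} give $N^\pm=O(\sqrt Q)$. Since $N^++N^-\ge m^++m^-\ge m/2$, we get $Q=\Omega(m^2)$. Fact \ref{fact:weights} gives $m^2=O(\mu\sqrt Q)=O(n/\sqrt Q)$. The first three claims follow. By the third, $|t(x)|=O(1)$ for at least half of the elements of $B$. Each value of $t$ is taken at most $2w_2+1$ times, so $w_2=\Omega(m)$. This is the fourth claim.

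\subsection{Removing the outliers}
Proposition \ref{prop:local} is sharp only when $L_1=o(m)$. This can fail if a few elements have a large value of $|t(x)|$, so we delete those elements and start again.

Since $\gamma>3$, in proving Theorems \ref{thm:main} and \ref{thm:stability} we may assume that $m^3\ge3n$. Put
$$\tilde A:=\{x\in B:|t(x)|\le n^\ep\}.$$
By \eqref{eq:orders}, $|A\setminus\tilde A|=O(mn^{-\ep})$, and so $|\tilde A|^3\ge5n/2$. Apply Corollary \ref{cor:structure} and all the arguments above to $\tilde A$, marking the resulting objects with a tilde. Note that $s/2\le\tilde s\le s$.

The set $\Sigma(\tilde A')$ lies in $[0,sn]$, and it meets at most $2sn^\ep+1$ residue classes modulo the \emph{old} modulus $Q$. Therefore
$$\tilde L_1\tilde L_2=O(|\Sigma(\tilde A')|)=O(sn^\ep\cdot sn/Q)=O(s^2mn^\ep).$$
By \eqref{eq:orders} for $\tilde A$ we have $\tilde L_2=\Omega(sm)$. Hence
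$$\tilde L_1=O(sn^\ep)=O(mn^{-3\ep}).$$

\subsection{Conclusion}
From here on we work with the new objects and drop the tildes, keeping $m=|A|$. By Proposition \ref{prop:local}, $m^-\le N^-\le L_1$ and $m^0\le n^{1/8}$. So
$$m^+=m-O(mn^{-\ep}).$$
In particular $N^+\ge m^+>4L_1$, and the same proposition gives $N^+\le\kappa(q_1,Q)$. By Fact \ref{fact:weights} and \eqref{eq:orders},
\begin{equation}\label{eq:final}
(m^+)^3\le\mu(N^+)^2\le(n+Q)\frac{\kappa(q_1,Q)^2}Q\le\gamma n+O(n^{2/3}).
\end{equation}
Thus $m\le(\gamma n)^{1/3}+O(n^{1/3-\ep})$. Together with Proposition \ref{prop:gamma} and Section \ref{sec:lower}, this proves Theorem \ref{thm:main}.

Finally, suppose that $m^3=(\gamma+o(1))n$. Then all the terms in \eqref{eq:final} are asymptotically equal. By Proposition \ref{prop:gamma}, $\gamma$ is an isolated value of the ratio, so $\kappa(q_1,Q)^2=\gamma Q$ for large $n$. With $\theta:=\sqrt{m^+/\mu}$ we also have $N^+=(1+o(1))\theta m^+$. Fact \ref{fact:weights} now gives
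$$\theta^2+1\le(2+o(1))\theta,$$
so $\theta=1+o(1)$. Hence both $N^+$ and $\mu$ are $(1+o(1))m$. At most $N^+-m^+=o(m)$ elements have $t(x)\ge2$. So all but $o(m)$ elements of $A$ have $t(x)=1$, and are congruent to $q_1$ modulo $Q$. This residue class has at most $\mu=(1+o(1))m$ elements in $[n]$, which proves Theorem \ref{thm:stability}. \qed

\end{document}
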